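\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\st}{state}
\DeclareMathOperator{\ans}{answer}
\title{The Tur\'an spectrum of single hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The Tur\'an density of a uniform hypergraph \(F\) is the largest limiting edge density of hypergraphs avoiding \(F\). We determine the set of all such densities. A number \(\alpha\in[0,1)\) occurs if and only if a nondeterministic Turing machine can approximate it from below to within \(2^{-d}\) in time \(2^{O(d)}\). Each such \(\alpha\) is also the \(\ell\)-degree Tur\'an density of a single \(k\)-graph for all large \(k\) and all \(1\le\ell<k\). In particular, every algebraic number in \([0,1)\) is the Tur\'an density of a single hypergraph, and so are \(1/e\), \(\log2\) and the Tur\'an density of every finite family.
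\end{abstract}

\section{Introduction}

Let \(1\le\ell<k\), and let \(\F\) be a nonempty family of \(k\)-uniform hypergraphs (\(k\)-graphs), each having an edge. Write \(\delta_\ell(H)\) for the least number of edges of \(H\) through an \(\ell\)-set, and \(\mathrm{ex}_\ell(n,\F)\) for its largest value among \(n\)-vertex \(k\)-graphs containing no member of \(\F\). The limit
\[
 \pi_\ell(\F)=\lim_{n\to\infty}\frac{\mathrm{ex}_\ell(n,\F)}{\binom{n-\ell}{k-\ell}}
\]
exists~\cite{LM} and is called the \emph{\(\ell\)-degree Tur\'an density}. The case \(\ell=1\) is the ordinary Tur\'an density \(\pi(\F)\), and the case \(\ell=k-1\) is the codegree density. We denote by \(\Pi^k_\ell\) the set of values \(\pi_\ell(F)\) taken by single \(k\)-graphs, and put \(\Pi^k=\Pi^k_1\).

By the Erd\H{o}s--Stone--Simonovits theorem, \(\Pi^2=\{0,1/2,2/3,\ldots\}\). A long line of work asks what replaces this list for hypergraphs.

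Infinite families realize continuum many ordinary densities~\cite{P}, and even whole intervals~\cite{LP}. For \(\ell\ge2\) they realize all of \([0,1)\)~\cite{LL,GPRS}.

Finite families realize only countably many numbers. Irrational values were found by Baber and Talbot~\cite{BT} and by Pikhurko~\cite{P}, values of unbounded algebraic degree by Liu and Pikhurko~\cite{LPDegree}, and transcendental values by Li, Liu and Liu (see~\cite[Section~1]{LiLiu}). Gao, Pikhurko, Rong and Sun~\cite{GPRSfinite} obtained every rational in \([0,1)\) as the codegree density of a finite family.

Less is known for a single forbidden hypergraph. Conlon and Sch\"ulke~\cite{CS} proved that \(\Pi^k\) has infinitely many accumulation points for \(k\ge3\). Chen and Liu found its closure, \(\{0\}\cup[k!/k^k,1]\), for large \(k\) (see~\cite[Section~1]{XY}). Li and Liu~\cite{LiLiu} showed that equality of \(\pi(F)\) with a fixed rational is undecidable. Ai, Ding, Liu and Yang~\cite{ADLY} obtained values of unbounded algebraic degree. Most recently, Xiao and Yang~\cite{XY} proved that, for \(k\ge3\), every real number field is generated by members of \(\Pi^k_\ell\) close to one. These results do not tell us whether a given number is a Tur\'an density.

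The answer depends only on how hard the number is to compute. For a positive integer \(c\), let \(\N_c\) be the set of reals \(\alpha\) for which some nondeterministic Turing machine, given an integer \(d\), stops within \(O(2^{cd})\) steps and satisfies two conditions:
\begin{itemize}
\item every accepting run outputs, in binary, a dyadic rational that is at most \(\alpha\);
\item some accepting run outputs a number that is at least \(\alpha-2^{-d}\).
\end{itemize}
Put \(\N=\bigcup_c\N_c\). This is an exponential-time version of Ko's NP real numbers~\cite{Ko}.

\begin{theorem}\label{thm:main}
For \(\alpha\in[0,1)\) the following are equivalent.
\begin{enumerate}
\item[(i)] \(\alpha=\pi(F)\) for some \(k\) and some single \(k\)-graph \(F\).
\item[(ii)] \(\alpha=\pi(\F)\) for some \(k\) and some finite family \(\F\) of \(k\)-graphs.
\item[(iii)] \(\alpha\in\N\).
\end{enumerate}
\end{theorem}

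The substance is that (iii) implies (i). We prove this for all minimum degrees, in every uniformity beyond a bound that depends on \(\alpha\) only through \(c\) and its distance from \(0\) and \(1\).

\begin{theorem}\label{thm:uniform}
For every \(c\) and \(\delta>0\) there is \(k_0\) such that
\[
 \N_c\cap[\delta,1-\delta]\subseteq\Pi^k_\ell\qquad\text{for all }k\ge k_0\text{ and }1\le\ell<k.
\]
If \(\ell=1\) or \(\ell\ge k/2\), the interval may be replaced by \([\delta,1)\).
\end{theorem}

The class \(\N_1\) contains every number whose digits can be computed in polynomial time. Thus, in any one sufficiently large uniformity, all algebraic numbers in \([1/100,1)\) are ordinary densities and codegree densities of single hypergraphs, as are \(1/e\) and \(\log2\). The dependence on \(\delta\) is necessary, since \(\Pi^k\) misses \((0,k!/k^k)\). We do not determine \(\Pi^k\) for an individual \(k\ge3\), and we leave open whether \(\Pi^k_\ell\subseteq\N\) when \(\ell\ge2\).

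Section~\ref{sec:prelim} collects the tools and shows that (ii) implies (iii). In Section~\ref{sec:encoding}, we use probabilistically checkable proofs to express a member of \(\N_c\) as the exact value of an extremal problem for labelled set systems. In Section~\ref{sec:ordinary}, we substitute such a system for one vertex of a nearly complete hypergraph and pass to a single forbidden hypergraph. In Section~\ref{sec:degrees}, we treat \(\ell\ge2\), first for large \(k-\ell\) and then for bounded \(k-\ell\), and complete the proofs.

\section{Preliminaries}\label{sec:prelim}

The link \(L_H(S)\) consists of the sets \(e\setminus S\) with \(S\subseteq e\in E(H)\). A set is \emph{covered} if it lies in an edge. We write \(F\to H\) if there is a homomorphism, that is, a map sending every edge of \(F\) bijectively to an edge of \(H\). Otherwise \(H\) is \emph{\(F\)-hom-free}. The Lagrangian \(\lambda(H)\) of a \(k\)-graph is the maximum, over probability weightings of its vertices, of the probability that \(k\) independent samples form an edge. We use three standard facts~\cite{FR,Keevash}.
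\begin{enumerate}
\item[(L1)] Some optimal weighting has a support that induces a \(k\)-graph with all pairs covered.
\item[(L2)] If \(v\) is in the support of an optimal weighting, then \(\lambda(L_H(v))\ge\lambda(H)\).
\item[(L3)] \(\pi(\F)\) is the supremum of \(\lambda(H)\) over \(\F\)-hom-free \(H\).
\end{enumerate}

The product of \(k\)-graphs \(H_1,\ldots,H_t\) has vertex set \(\prod V(H_i)\), and its edges are the \(k\)-sets that project to an edge in each coordinate. Following~\cite{LiLiuSingle,LiLiu,XY}, we use products to merge several forbidden hypergraphs into one. Blow-up invariance~\cite{LM} gives
\begin{equation}\label{eq:product}
 \pi_\ell(H_1\times\cdots\times H_t)\le\pi_\ell(\{H_1,\ldots,H_t\});
\end{equation}
see~\cite[Lemma~2.1]{XY}. For the reverse bound in the ordinary case we need the following result.

\begin{theorem}[Greenwell and Lov\'asz~\cite{GL}]\label{thm:GL}
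Let \(q\ge3\). Colour \([q]^t\) with \(q\) colours so that points differing in every coordinate get different colours. Then the colouring is a bijection applied to one coordinate.
\end{theorem}

We also use the PCP theorem in the form that has both an efficient verifier and logarithmic randomness. It is a special case of the results of Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan~\cite{BGHSV}; see also~\cite{Mie}.

\begin{theorem}[Efficient PCPs]\label{thm:PCP}
Let \(\cL\) be a language recognized in nondeterministic time \(2^{O(d)}\) on words of length \(d\). There are constants \(Q\) and \(R\ge10\) and a polynomial-time algorithm with the following property. Given a word \(\omega\) of length \(d\) and a seed in \(\{0,1\}^{Rd}\), it outputs \(Q\) addresses in \(\{0,1\}^{Rd}\) and a set of accepted answers in \(\{0,1\}^Q\). If \(\omega\in\cL\), then some function \(\{0,1\}^{Rd}\to\{0,1\}\), evaluated at these addresses, gives an accepted answer for every seed. If \(\omega\notin\cL\), no function does so for more than half of the seeds.
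\end{theorem}

We finish with two simple properties of \(\N\).

\begin{lemma}\label{lem:closure}
Let \(\alpha\in\N_c\). Suppose that \(f\) is nondecreasing, Lipschitz and semialgebraic over \(\Q\) on an open interval containing \(\alpha\). Then \(f(\alpha)\in\N_c\).
\end{lemma}
\begin{proof}
Fix a dyadic \(a_0<\alpha\) in the interval. Run the machine for \(\alpha\) on \(d+O(1)\), round its output down to \(d+O(1)\) places, and let \(a\) be the larger of this number and \(a_0\). By quantifier elimination, \(y\le f(a)\) is a fixed Boolean combination of rational polynomial inequalities. Bisection therefore approximates \(f(a)\) from below to within \(2^{-d-1}\) in time polynomial in \(d\).
\end{proof}

\begin{lemma}\label{lem:necessary}
The Tur\'an density of a finite family \(\F\) of \(k\)-graphs lies in \(\N\).
\end{lemma}
\begin{proof}
We use the usual approximation scheme~\cite[Section~2]{Keevash}. Put \(n=k^22^d\). Guess a \(k\)-graph \(J\) on \([n]\), check in time polynomial in \(n\) that it is \(\F\)-hom-free, and output \(k!|E(J)|/n^k\) rounded down to \(d+1\) places. By (L3) the output is at most \(\pi(\F)\). Conversely, take \(n\) independent samples from an optimally weighted \(\F\)-hom-free \(H\), and pull back its edges to \([n]\). The resulting \(J\) is \(\F\)-hom-free, and the mean of \(k!|E(J)|/n^k\) is at least \(\lambda(H)-\binom k2/n\). By (L3), some output is at least \(\pi(\F)-2^{-d}\).
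\end{proof}

\section{Encoding a real number}\label{sec:encoding}

We first realize the members of \(\N_c\) in a more flexible extremal problem. Let \(\Lambda\) be a disjoint union of nonempty finite sets \(\Lambda_1,\ldots,\Lambda_r\). A \emph{labelled system} is a finite set \(X\) in which each \(j\)-subset, \(1\le j\le r\), carries some labels from \(\Lambda_j\), possibly none. A homomorphism sends each set with label \(a\) bijectively to a set with label \(a\). A system is \emph{thin} if its vertices have an \(r\)-colouring in which no labelled set repeats a colour. Given a probability measure on \(X\) and \(a\in\Lambda_j\), let \(p(a)\) be the probability that \(j\) independent samples form a \(j\)-set with label \(a\). Put \(p_j=\sum_{a\in\Lambda_j}p(a)\).

\begin{theorem}\label{thm:encoding}
For every \(c\) there are \(r\ge3\), a label set \(\Lambda\), a constant \(M\) and rationals \(0\le\gamma_0<\gamma_1\le|\Lambda_r|\) as follows. For every \(\gamma\in\N_c\cap[\gamma_0,\gamma_1]\) there is a finite family \(\W\) of thin systems with the two properties below. Here a system is \emph{admissible} if it receives no homomorphism from a member of \(\W\).
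\begin{enumerate}
\item[(a)] Every admissible system, with any measure, satisfies \(p_j\le1\) for \(j<r\) and
\[
 p_r\le\gamma+M\sum_{j<r}(1-p_j).
\]
\item[(b)] Along some sequence of admissible systems and measures, \(p_r\to\gamma\) and \(p_j\to1\) for \(j<r\).
\end{enumerate}
\end{theorem}

It will be important that only \(\W\) depends on \(\gamma\). Encoding a computation by local rules, and making missing information costly, are ideas used by Li and Liu~\cite{LiLiu}. The difficulty here is exactness. A system may break the rules on a set of measure \(\varepsilon\), and must then gain only \(O(\varepsilon)\), although certifying \(\gamma\) to this precision takes far more than \(1/\varepsilon\) steps. We therefore record only the short computations of a PCP verifier, at all scales at once. All implied constants in this section depend only on \(c\).

\subsection{Words and reports}

A \emph{letter} is a pair consisting of a symbol in \(\{0,1,\#\}\) and a digit in \(\{0,\ldots,31\}\). For a word \(\omega\) with digits \(b_1,\ldots,b_d\), put \(v(\omega)=\sum_jb_j32^{-j}\). Fix a universal nondeterministic machine with at most quadratic slowdown, whose programs may be padded with zeros. A word \(\omega\) of length \(d\) belongs to \(\cL\) in either of two cases:
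\begin{itemize}
\item it contains no \(\#\);
\item the program formed by the symbols before its first \(\#\), simulated on input \(5d\) for \(2^{11cd}\) steps, has an accepting run with output at least \(1-v(\omega)-2\cdot32^{-d}\).
\end{itemize}
Apply Theorem~\ref{thm:PCP} to \(\cL\), and fix its verifier and the constants \(Q,R\).

\begin{lemma}\label{lem:word}
For each \(\beta\in\N_c\cap[0,1]\) there are an infinite word \(\omega^\beta\) and an integer \(d_0\) as follows. All prefixes of \(\omega^\beta\) lie in \(\cL\), and their values tend to \(1-\beta\). If \(\omega\in\cL\) has length \(d\) and agrees with \(\omega^\beta\) in its first \(\min(d,d_0)\) letters, then \(v(\omega)\ge1-\beta-2\cdot32^{-d}\).
\end{lemma}
\begin{proof}
Take the digits from a base \(32\) expansion of \(1-\beta\). As symbols take a program for \(\beta\), padded so that the first \(\#\) is in place \(d_0\). Choose \(d_0\) so large that the simulation finishes for all \(d\ge d_0\). The prefix of length \(d\) has value \(v\ge1-\beta-32^{-d}\), and some run outputs at least \(\beta-32^{-d}\ge1-v-2\cdot32^{-d}\). So the prefix lies in \(\cL\). The last assertion is clear for \(d<d_0\), and for \(d\ge d_0\) it holds because every output is at most \(\beta\).
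\end{proof}

Consider an infinite word \(\omega\) and infinite bit streams numbered \(0,\ldots,R\). At stage \(d\), run the verifier on the first \(d\) letters of \(\omega\), with the seed formed by the first \(d\) bits of streams \(1,\ldots,R\). Split each address into \(R\) segments of length \(d\). The \emph{\(d\)th report} consists of:
\begin{itemize}
\item the digit \(b_d\) and the set of accepted answers;
\item all pairs \((m,a)\in[Q]\times[R]\) for which segment \(a\) of address \(m\) equals the first \(d\) bits of stream \(0\);
\item a sign for each two streams, equal to \(1\) if their first \(d\) bits agree, to \(-1\) if they first differ at bit \(d\), and to \(0\) otherwise.
\end{itemize}
Reports range over a finite set and can be computed in time polynomial in \(d\). A clocked Turing machine that computes them in turn gives a cellular automaton on the cells \(1,2,\ldots\) with finitely many states. The state of cell \(j\) at time \(1\) is determined by the \(j\)th letter and the \(j\)th bits. Each later state is determined by the previous states of the cell and its neighbours, with a separate rule for cell \(1\). Cell \(1\) shows the \(d\)th report at a time \(\tau_d\), and no report appears at any other cell or time. The times \(\tau_d\) increase, do not depend on the input, and satisfy \(d<\tau_d\le(d+1)^{O(1)}\).

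\subsection{Structures and their defect}

A \emph{structure} has \(R+3\) finite \emph{sorts}, each with a probability measure \(\mu\). They are sets \(X_0,\ldots,X_R\) of \emph{points}, a set of \emph{times} and a set of \emph{positions}. A \emph{transversal} consists of one point from each of \(X_1,\ldots,X_R\). The structure carries the following data.
\begin{itemize}
\item Each time and each position has a residue modulo \(3\), may be marked \emph{first}, and has a set of neighbours in \(X_0\). There is a graph on the times and a graph on the positions. We write \(y\prec y'\), and call \(y'\) a \emph{successor} of \(y\), if they are adjacent and the residue increases by one.
\item Each position has a letter, and each point has a bit at each position.
\item For each set \(\bar x\) of points of distinct sorts, each time \(i\) and each position \(j\), there is a state \(\st(\bar x,i,j)\) of the automaton.
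\item Each transversal \(\rho\) has a \emph{charge} in \(\{0,\ldots,31\}\). For each time \(i\), the value \(\ans(\rho,i)\) is either undefined or an element of \(\{0,1\}^Q\).
\end{itemize}
A point of \(X_a\) is meant to supply stream \(a\), with zero streams for the sorts absent from \(\bar x\). The residues ensure that every datum is attached to an unordered set.

Fix \(\beta\in\N_c\cap[0,1]\). A structure is \emph{valid} if it contains none of the following.
\begin{enumerate}
\item[(V1)] Positions \(y_1\prec\cdots\prec y_m\), with \(m\le d_0\) and \(y_1\) first, such that the letter of \(y_m\) is not the \(m\)th letter of \(\omega^\beta\).
\item[(V2)] Transversals \(\rho,\rho'\), points \(x_1,\ldots,x_R\in X_0\), a time \(i\), a position \(j\) and \(m,m'\in[Q]\) as follows. For every \(a\in[R]\), \(\st(\rho\cup\{x_a\},i,j)\) reports \((m,a)\) and \(\st(\rho'\cup\{x_a\},i,j)\) reports \((m',a)\). The bits \(\ans(\rho,i)_m\) and \(\ans(\rho',i)_{m'}\) are defined and different.
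\item[(V3)] A transversal \(\{x_1,\ldots,x_R\}\) with \(x_a\in X_a\), a digit \(b\) exceeding its charge, a time \(i\) and a position \(j\) as follows. For each \(a\in[5]\), \(\st(\{x_{2a-1},x_{2a}\},i,j)\) reports the digit \(b\) and the sign \(-1\) for streams \(2a-1,2a\).
\end{enumerate}
Rule (V2) is a version of the consistency condition of Feige, Goldwasser, Lov\'asz, Safra and Szegedy~\cite{FGLSS}.

The remaining requirements may fail, at a price. For a time or position \(y\), let \(s(y)\) be the measure of its successors and \(t(y)\) the measure of its neighbours in \(X_0\). The \emph{defect} is the sum of the following nonnegative terms, in which all variables are sampled independently.
\begin{enumerate}
\item[(D1)] For the times and for the positions,
\begin{multline*}
 \bigl(\mu(\text{first})-\tfrac12\bigr)^2+\E\bigl[1_{y\text{ first}}(t(y)-1)^2\bigr]+\E\bigl[(s(y)-\tfrac14t(y)^2)^2\bigr]\\
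 +\E\bigl[1_{y\prec y'}\bigl(t(y')(1+t(y))-t(y)\bigr)^2\bigr].
\end{multline*}
\item[(D2)] For each choice of the sorts of \(\bar x\), the probabilities of three events:
\begin{itemize}
\item \(i\) is first, and \(\st(\bar x,i,j)\) is not the initial state given by the letter and bits at \(j\);
\item \(i\prec i'\), \(j\prec j'\), \(j\) is first, and the rule for cell \(1\) fails at \(\st(\bar x,i',j)\);
\item \(i\prec i'\), \(j\prec j'\prec j''\), and the rule for the other cells fails at \(\st(\bar x,i',j')\).
\end{itemize}
\item[(D3)] For all distinct \(a,a'\), the quantity \(\E_{x'\in X_{a'},\,i,\,j}\bigl(\E_{x\in X_a}\sigma\bigr)^2\). Here \(\sigma\) is the sign for streams \(a,a'\) reported by \(\st(\{x,x'\},i,j)\), or zero if there is no report.
\item[(D4)] The probability that \(\st(\rho,i,j)\) shows a report and \(\ans(\rho,i)\) is not among its accepted answers.
\end{enumerate}

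\begin{lemma}\label{lem:charge}
There is an integer \(C=C(c)\) such that every valid structure of defect \(\varepsilon\) has mean charge at least \(1-\beta-C\varepsilon\). Along some sequence of valid structures the defect tends to zero and the mean charge tends to \(1-\beta\).
\end{lemma}
\begin{proof}
We begin with the sequence. Let each \(X_a\) be \(\{0,1\}^n\), with the uniform measure and its natural bits. Let the times and the positions be copies of \([n]\), with only \(1\) first and with \(m\prec m+1\) for \(m\le n-2\). Give \(1\) measure \(1/2\), give \(m+1\) measure \(1/(4m^2)\) for \(m\le n-2\), and give \(n\) the positive remainder. Make \(t(n)=0\) and \(|t(m)-1/m|\le2^{-n}\) for \(m<n\).

Use the letters of \(\omega^\beta\) and the true states of the automaton, extending the streams by zeros. At time \(\tau_d\), read the answers from a function accepted for every seed. Give a transversal charge \(b_d\) if its five pairs in (V3) all first differ at the same bit \(d\), and charge zero otherwise. This structure is valid. Only (D1) contributes to its defect, and this contribution tends to zero. The mean charge is \(\sum_{d\le n}b_d32^{-d}\).

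For the inequality, let \(\varepsilon>0\) be any upper bound on the defect. Let \(C_0\) be a large constant; the implied constants below do not depend on it. We may assume \(32C_0\varepsilon\le1\), since otherwise the claim is trivial for \(C\ge32C_0\). Let \(D\ge1\) be maximal with
\begin{equation}\label{eq:depth}
 32^DC_0\varepsilon\le1.
\end{equation}

\emph{Choosing two chains.} Among the times, choose \(y_1\) at random from the first vertices, which have measure at least \(1/4\). Given \(y_m\), stop if \(m=\tau_D\) or \(s(y_m)<1/(16m^2)\). Otherwise choose a random successor \(y_{m+1}\). Do the same independently among the positions. Given the past, \(y_m\) equals a specified vertex \(y\) with probability at most \(16m^2\mu(y)\).

Apart from \((\mu(\text{first})-1/2)^2\), each term of the defect is the mean of a nonnegative function of at most five times and positions, the points having been averaged out. Evaluate it at members of the chains with specified indices, distinct within each chain, and count the value as zero if a chain stops too early. If the largest index is \(m\), the expected value is \(O(m^{10}\varepsilon)\), and there are \(O(m^5)\) such choices. By Markov's inequality and a union bound, we can fix chains for which all these values are \(O(m^{17}\varepsilon)\).

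The map \(t\mapsto t/(1+t)\) is \(1\)-Lipschitz on \([0,1]\) and sends \(1/m\) to \(1/(m+1)\). Hence (D1) gives
\[
 t(y_m)=1/m+O(m^{10}\sqrt\varepsilon),\qquad s(y_m)=1/(4m^2)+O(m^{10}\sqrt\varepsilon).
\]
As \(\tau_D\) is polynomially bounded, \eqref{eq:depth} shows that both chains reach length \(\tau_D\) when \(C_0\) is large. Denote them by \((i_m)\) and \((j_m)\).

Reading along \((j_m)\) gives a word, and a bit string for every point. Let \(\omega\) be the first \(D\) letters of the word, with digits \(b_1,\ldots,b_D\). For \(d\le D\), call \(\bar x\) \emph{correct at \(d\)} if \(\st(\bar x,i_{\tau_d},j_1)\) shows the true \(d\)th report for these inputs. Correctness follows from \(O(\tau_d^2)\) instances of the rules in (D2). Therefore, for each choice of sorts,
\begin{equation}\label{eq:correct}
 \Pr(\bar x\text{ is not correct at }d)=O(\tau_d^{19}\varepsilon)=O(2^d\varepsilon).
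\end{equation}

\emph{The bits are nearly uniform.} Let \(\mu_a(u)\) be the measure of the points of \(X_a\) whose string starts with \(u\). By (D3) and \eqref{eq:correct}, for \(a\ne a'\) and \(d\le D\),
\[
 \sum_{u\in\{0,1\}^{d-1}}\mu_{a'}(u)\bigl(\mu_a(u0)-\mu_a(u1)\bigr)^2=O(2^d\varepsilon).
\]
If \(\mu_{a'}(u)\ge2^{-d}\), this gives \(|\mu_a(u0)-\mu_a(u1)|=O(2^d\sqrt\varepsilon)\). Induction on \(d\) yields
\begin{equation}\label{eq:uniform}
 \mu_a(u)=2^{-d}+O(2^d\sqrt\varepsilon)\qquad(u\in\{0,1\}^d,\ d\le D).
\end{equation}
Indeed, the inherited error is halved at each step, and by \eqref{eq:depth} the relative error in \eqref{eq:uniform} is \(O(C_0^{-1/2})\). We may assume that this relative error is at most \(1/(10R)\).

\emph{The word lies in \(\cL\).} Call a transversal \(\rho\) \emph{good} if it is correct at \(D\), its answer at \(i_{\tau_D}\) is accepted, and \(\rho\cup\{x\}\) is correct at \(D\) for all \(x\in X_0\) outside a set of measure \(2^{-D}/4\). By (D4), \eqref{eq:correct} and Markov's inequality, the other transversals have measure \(O(4^D\varepsilon)\), which is below \(1/10\).

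Suppose that two good transversals, possibly equal, query the same address. The points of \(X_0\) starting with a given segment of it have measure at least \(0.9\cdot2^{-D}\), so one of them avoids both exceptional sets. By (V2) the two answer bits agree. Thus one function on the addresses supplies the answers of all good transversals. Each seed arises with probability at most \((1+1/(10R))^R2^{-RD}<1.2\cdot2^{-RD}\). This function is therefore accepted for at least \(3/4\) of the seeds, and \(\omega\in\cL\). Now (V1), Lemma~\ref{lem:word} and the maximality of \(D\) give
\begin{equation}\label{eq:value}
 v(\omega)\ge1-\beta-2\cdot32^{-D}\ge1-\beta-64C_0\varepsilon.
\end{equation}

\emph{The charge.} Random points of \(X_a\) and \(X_{a'}\) first differ at bit \(d\) with probability \(\sum_{u\in\{0,1\}^d}\mu_a(u)\mu_{a'}(\tilde u)\), where \(\tilde u\) is \(u\) with its last bit changed. The errors in \eqref{eq:uniform} sum to zero over \(u\), so the linear terms cancel and this probability is \(2^{-d}+O(8^d\varepsilon)\). By \eqref{eq:correct}, the same estimate holds if we also require correctness at \(d\).

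The five pairs in (V3) are independent. With probability \(32^{-d}(1+O(16^d\varepsilon))\) they all first differ at \(d\) and are correct at \(d\), and then the charge is at least \(b_d\). These events are disjoint for distinct \(d\). The mean charge is thus at least
\[
 \sum_{d\le D}b_d32^{-d}\bigl(1-O(16^d\varepsilon)\bigr)\ge v(\omega)-O(\varepsilon).
\]
Together with \eqref{eq:value}, this proves the lemma.
\end{proof}

\subsection{From structures to labels}

\begin{proof}[Proof of Theorem~\ref{thm:encoding}]
Put \(r=4(R+3)\) and
\[
 \Phi=1-(\text{mean charge})-C\cdot(\text{defect}).
\]
By Lemma~\ref{lem:charge}, the supremum of \(\Phi\) over valid structures is \(\beta\). Expanding the squares writes \(\Phi\) as the mean of a rational-valued function of the data on four independent samples from each sort. This function does not depend on \(\beta\). Symmetrize it within each sort, rescale it and add a constant. We obtain a function \(f\) with nonnegative integer values and mean \(\kappa_0+\kappa_1\Phi\), for rationals \(\kappa_0\ge0\) and \(\kappa_1>0\). Set \(f=0\) on \(r\)-tuples that do not have four entries of each sort.

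Now let the sorts have arbitrary total masses summing to one. By the AM--GM inequality, the probability that \(r\) samples include four of each sort is largest for equal masses. Call this maximum \(\kappa_2\), and put \(\gamma_0=\kappa_2\kappa_0\) and \(\gamma_1=\kappa_2(\kappa_0+\kappa_1)\). Given \(\gamma\), take \(\beta=(\gamma-\gamma_0)/(\gamma_1-\gamma_0)\), which is in \(\N_c\) by Lemma~\ref{lem:closure}. The supremum of \(\E f\) over valid structures and all measures on them is then \(\gamma\).

For \(j<r\), let a label in \(\Lambda_j\) list a value for every kind of datum on a \(j\)-set, including the sort when \(j=1\). Entries that do not apply to the sorts of the set are ignored. Identify \(\Lambda_r\) with \([n_0]\), where \(n_0\ge\max(\max f,\gamma_1)\). The family \(\W\) consists of:
\begin{itemize}
\item every set of size less than \(r\) with two labels;
\item every \(r\)-set that has one label on each nonempty proper subset and itself has a label exceeding the resulting value of \(f\);
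\item every system that describes one of (V1)--(V3), with a labelled vertex for each variable and a label on each set whose data are mentioned.
\end{itemize}
Each member is a path or has at most \(r\) vertices, so it is thin.

Let \(X\) be admissible. Clearly \(p_j\le1\) for \(j<r\). We complete \(X\) to a structure. Put every unlabelled vertex in \(X_0\). On each larger set that is unlabelled or contains an unlabelled vertex, use default data: no adjacency, bit zero, a state with no report, an undefined answer and charge \(31\). No default datum can take part in (V1)--(V3), so the structure is valid and \(\E f\le\gamma\). (If a sort has measure zero, then \(\E f=0\).) An \(r\)-set whose nonempty proper subsets are all labelled has at most \(f\) labels. A union bound now gives (a) with \(M=2^rn_0\).

For (b), take the sequence in Lemma~\ref{lem:charge} with equal masses on the sorts. Split every vertex into a growing number of clones, which inherit its data. Label each set of size less than \(r\) by its data, and give each \(r\)-set the labels \(1,\ldots,f\). These systems are admissible, and the probability of a repeated sample tends to zero.
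\end{proof}

\section{Ordinary densities}\label{sec:ordinary}

We substitute a labelled system for one vertex of a nearly complete \(k\)-graph on \(q\) vertices. We choose \(q\) so that every \(k\)-graph of Lagrangian above \(\alpha\) has \(q\) vertices whose pairs all have rich links. Theorem~\ref{thm:GL} will then control the homomorphisms from a product.

\begin{theorem}\label{thm:ordinary}
If \(k\) is sufficiently large in terms of \(c\) and \(\delta\), then \(\N_c\cap[\delta,1-\delta]\subseteq\Pi^k\).
\end{theorem}

Fix \(\alpha\) in this set, and take \(r,\Lambda,M,\gamma_0,\gamma_1\) from Theorem~\ref{thm:encoding}. Asymptotic notation refers to \(k\to\infty\), with constants depending only on \(c\) and \(\delta\).

\subsection{The extremal patterns}

The complete \(k\)-graph on \(n\) vertices has Lagrangian \(\lambda_n=\prod_{i<k}(1-i/n)\). Put \(\theta=\exp(-k^{3/4})\), and define \(q\) and \(\Delta\) by
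\[
 \lambda_{q-1}+\theta<\alpha\le\lambda_q+\theta,\qquad\Delta=\alpha-\lambda_{q-1}.
\]
Since \(1-\binom k2/n\le\lambda_n\le\exp(-\binom k2/n)\), we have
\begin{equation}\label{eq:q}
 q=\Theta(k^2),\qquad\tbinom k2/q\ge\delta-o(1),\qquad\lambda_q/\lambda_{q-1}=1+\Theta(k^{-2}).
\end{equation}
We say that we are in the \emph{boundary case} if \(\alpha>\lambda_q-\theta\). Then \(\Delta=\Omega(k^{-2})\).

Let \(\Sigma=Y\sqcup Z\sqcup\{*\}\) have \(q\) elements, where \(z=|Z|=2|\Lambda|\). Choose disjoint perfect matchings \(M_a\) on \(Z\) for \(a\in\Lambda\). Divide \(Y\) as equally as possible into \(2k\) \emph{blocks}. In the boundary case, divide each block as equally as possible into \(\lceil\sqrt k\rceil\) \emph{cells}. Otherwise the cells are the blocks. Let \(N\) be \(z+1\) plus the number of cells, and let \(\eta\) be the Lagrangian of the complete \((k-r)\)-graph on \(N\) vertices. Then \(\eta\le e^{-\Omega(\sqrt k)}\) in the boundary case, and \(\eta\le e^{-\Omega(k)}\) otherwise. In both cases
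\begin{equation}\label{eq:eta}
 k^r\eta=o(\Delta).
\end{equation}

A \emph{profile} is a multiset of \(k\) elements of \(\Sigma\). Three kinds are \emph{allowed}.
\begin{itemize}
\item A profile has \emph{label} \(a\in\Lambda_j\) if it consists of \(j\) stars, an edge of \(M_a\), and \(k-j-2\) elements of distinct blocks.
\item A \(k\)-subset of \(\Sigma\) is \emph{plain}, unless it consists of the star, two elements of \(Z\), and \(k-3\) elements of distinct blocks.
\item In the boundary case, a profile is \emph{extra} if it consists of two stars and \(k-2\) elements of distinct cells.
\end{itemize}

Let \(x\) be a probability weighting of \(\Sigma\), and take \(k\) independent samples. Write \(P_\B(x)\) for the probability that their profile lies in a set \(\B\), and \(P^+(x)\) for the probability that it is allowed. The allowed profiles with at least two stars have probability at most \(\sum_{j=2}^r\binom kj\eta\le k^r\eta\). Let \(e_i\) be the \(i\)th elementary symmetric polynomial, and let \(E_i\) be its value on the weights of the blocks. The profiles with label \(a\in\Lambda_j\) have probability
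\begin{equation}\label{eq:w}
 w(a,x)=\frac{k!}{j!}\,x_*^jE_{k-j-2}\sum_{vv'\in M_a}x_vx_{v'}.
\end{equation}
There are only \(2k\) blocks, so
\begin{equation}\label{eq:small}
 k!E_{k-j-2}\le e^{-\Omega(k)}\qquad(1\le j\le r).
\end{equation}
Call \(x\) \emph{balanced} if it is constant on \(Z\). Then \(w(a,x)\) depends on \(a\) only through \(j\), and we denote it by \(w_j(x)\).

\begin{lemma}\label{lem:weights}
If \(P^+(x)\ge\alpha-\Delta/2\), then \(\sum_v(x_v-1/q)^2=O(k^{-3})\), and hence \(\max_vx_v=O(k^{-3/2})\). If \(x\) is also balanced, then \(w_r(x)\ge e^{-O(k)}\) and \(w_{j+1}(x)=o(w_j(x))\) for \(j<r\).
\end{lemma}
\begin{proof}
By \eqref{eq:eta}, \(k!e_k(x)\ge\lambda_{q-1}+\Delta/3\). Put \(V=\sum_v(x_v-1/q)^2\). As \(2e_2(x)=1-1/q-V\), Maclaurin's inequality gives \(k!e_k(x)\le\lambda_q(1-V)^{k/2}\). Thus \(V=O(k^{-3})\) by \eqref{eq:q}. Also \(k!e_k(x)\le\lambda_{q-1}+kx_v\), so every \(x_v\) is at least \(\Delta/(3k)\ge\theta/(3k)\).

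By Cauchy--Schwarz, \(\sum_v|x_v-1/q|=o(1)\). Any \(k\) blocks therefore have total weight at least \(1/3\), and so \((i+1)E_{i+1}\ge E_i/3\) for \(i\le k\). In \eqref{eq:w} this gives \(w_{j+1}/w_j\le3kx_*=o(1)\). It also gives \(E_i\ge3^{-i}/i!\), and hence the bound on \(w_r\).
\end{proof}

For a set \(\B\) of plain and extra profiles and \(\gamma\in[\gamma_0,\gamma_1]\), define
\[
 \Psi_\B(\gamma)=\max_{x\text{ balanced}}\Bigl(P_\B(x)+\sum_{j<r}w_j(x)+\gamma w_r(x)\Bigr).
\]
The expression in brackets is at most \(P^+(x)\), since \(\gamma\le|\Lambda_r|\). Fix distinct \(u,u'\) in one block, and put \(Y_0=Y\setminus\{u,u'\}\). Let \(\B_0\) be the set of plain profiles that do not contain both \(u\) and \(u'\).

\begin{lemma}\label{lem:tune}
There are a set \(\B\supseteq\B_0\) of plain and extra profiles, invariant under permutations of \(Z\), and a number \(\gamma\in\N_c\cap[\gamma_0,\gamma_1]\) with \(\Psi_\B(\gamma)=\alpha\).
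\end{lemma}
\begin{proof}
No labelled profile contains both \(u\) and \(u'\). Hence (L1) gives \(\Psi_{\B_0}(\gamma_1)\le\lambda_{q-1}+k^r\eta<\alpha\). Under the uniform weighting, the plain profiles have probability at least \(\lambda_q-e^{-\Omega(k)}\) by \eqref{eq:small}. In the boundary case the extra profiles add at least \(q^{-2}(1-O(k^{-1/2}))^k\ge e^{-O(\sqrt k)}\). By the choice of \(\theta\), the total is at least \(\alpha\) in both cases.

Starting from \(\B_0\), add the remaining plain and extra profiles, one orbit under the permutations of \(Z\) at a time. Let \(\B\) be the first set with \(\Psi_\B(\gamma_1)\ge\alpha\), and let \(\B'\) be its predecessor. Suppose that \(\Psi_\B(\gamma_0)>\alpha\), with maximizer \(x\). By Lemma~\ref{lem:weights}, the last orbit has probability at most
\[
 2^zk!\,O(k^{-3/2})^k=e^{-\Omega(k\log k)}<(\gamma_1-\gamma_0)w_r(x).
\]
This gives \(\Psi_{\B'}(\gamma_1)>\alpha\), a contradiction. By continuity, \(\Psi_\B(\gamma)=\alpha\) for some \(\gamma\).

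If \(\gamma\) is an endpoint, it is rational. Otherwise, the lower bound on \(w_r\) shows that the difference quotients of \(\Psi_\B\) near \(\gamma\) are bounded below by a positive constant. The function \(\Psi_\B\) is semialgebraic over \(\Q\), so Lemma~\ref{lem:closure} applies to its local inverse.
\end{proof}

Fix these \(\B\) and \(\gamma\), and take \(\W\) from Theorem~\ref{thm:encoding}. For a labelled system \(X\), define a \(k\)-graph \(G(X)\) on \(Y\cup Z\cup X\). The vertices of \(X\) have colour \(*\), and every other vertex is its own colour, so each \(k\)-set has a profile. A \(k\)-set is an edge if its profile is in \(\B\), or if its profile has a label that is carried by its intersection with \(X\).

\begin{lemma}\label{lem:pattern}
The supremum of \(\lambda(G(X))\) over admissible \(X\) is \(\alpha\). It is approached by weightings in which the weights of the colours form a fixed maximizer for \(\Psi_\B(\gamma)\).
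\end{lemma}
\begin{proof}
Distribute the weight of \(*\) in a maximizer according to Theorem~\ref{thm:encoding}(b). Two samples from \(X\) are distinct with probability at least \(p_2\to1\), so the edge probability tends to \(\Psi_\B(\gamma)=\alpha\).

Suppose now that some weighting of \(G(X)\), with \(X\) admissible, has edge probability above \(\alpha\). It induces a weighting \(x\) of \(\Sigma\) and a measure on \(X\), and
\begin{equation}\label{eq:excess}
 \alpha<P_\B(x)+\sum_ap(a)w(a,x)\le P^+(x).
\end{equation}
Let \(\bar x\) be obtained by averaging \(x\) over \(Z\), and put \(V=\sum_{v\in Z}(x_v-\bar x_v)^2\). By invariance, \(P_\B(x)=\sum_iA_ie_i(x|_Z)\), where the \(A_i\ge0\) do not depend on \(x|_Z\). Averaging decreases no \(e_i\), and it increases \(e_2\) by \(V/2\). Since \(\B\supseteq\B_0\), Lemma~\ref{lem:weights} gives
\[
 A_2\ge k!e_{k-2}(x|_{Y_0})\ge(1-O(k^{-1/2}))^k\ge e^{-O(\sqrt k)}.
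\]
On the other hand, \(\sum_{vv'\in M_a}x_vx_{v'}\le\frac12\sum_{v\in Z}x_v^2\), so averaging decreases this sum by at most \(V/2\). By \eqref{eq:small}, each \(w(a,x)\) decreases by at most \(Ve^{-\Omega(k)}\). Thus \eqref{eq:excess} also holds for \(\bar x\).

At \(\bar x\) we have \(w_j\ge Mw_r\) for \(j<r\), by Lemma~\ref{lem:weights}. Theorem~\ref{thm:encoding}(a) now gives the contradiction
\[
 \alpha<P_\B(\bar x)+\sum_{j\le r}p_jw_j\le\Psi_\B(\gamma)-\sum_{j<r}(1-p_j)(w_j-Mw_r)\le\alpha.\qedhere
\]
\end{proof}

\subsection{A single forbidden hypergraph}

Two vertices of \(X\) can lie in a common edge of \(G(X)\), so Theorem~\ref{thm:GL} does not apply to covered pairs directly. We strengthen the pair-covering extensions of Mubayi~\cite{Mubayi} by iterating them in links. Define \((k-j)\)-graphs \(\Gamma_j\) for \(2\le j\le r+1\). Let \(\Gamma_{r+1}\) be one edge. To form \(\Gamma_j\), take \(N\) \emph{roots}, cover each pair of roots by an edge with new vertices, and place a new copy of \(\Gamma_{j+1}\) in the link of each root.

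\begin{lemma}\label{lem:gadget}
Let \(2\le j\le r+1\). Then \(\Gamma_j\to L\) for every \((k-j)\)-graph \(L\) with \(\lambda(L)>\eta\). For every \(j\)-subset \(A\) of a labelled system \(X\), the link \(L_{G(X)}(A)\) is \(\Gamma_j\)-hom-free.
\end{lemma}
\begin{proof}
Both statements are clear for \(j=r+1\), and we use downward induction. If \(j\le r\), every \((k-j)\)-graph on at most \(N\) vertices has Lagrangian at most \(\eta\). By (L1) and (L2), \(L\) has \(N\) pairwise covered vertices whose links have Lagrangian above \(\eta\). Map the roots to them.

An edge of \(L_{G(X)}(A)\) has at most one vertex in each cell. By the definition of \(N\), any \(N\) pairwise covered vertices of this link include some \(v\in X\setminus A\). A homomorphism from \(\Gamma_j\) would thus give \(\Gamma_{j+1}\to L_{G(X)}(A\cup\{v\})\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ordinary}]
Consider a \(k\)-graph \(H\) with a colouring by \(\Sigma\) that uses each colour other than \(*\) exactly once. Every edge whose profile has a label gives that label to its set of vertices of colour \(*\). This defines a labelled system \(X_H\). Call the colouring \emph{legal} if \(X_H\) is admissible and the profile of every edge is labelled or in \(\B\). In that case \(H\subseteq G(X_H)\), so \(\lambda(H)\le\alpha\).

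We claim that every \(H\) with \(\lambda(H)>\alpha\) has a subgraph \(H^*\), of order bounded independently of \(H\), with sets \(K\subseteq U\subseteq V(H^*)\) such that:
\begin{enumerate}
\item[(a)] \(|K|=q\), \(K\) contains an edge, and \(\Gamma_2\to L_{H^*}(S)\) for every pair \(S\subseteq K\);
\item[(b)] all pairs in \(U\) are covered in \(H^*\);
\item[(c)] no bijection \(K\to\Sigma\), extended by \(*\) on \(U\setminus K\), is a legal colouring of \(H^*[U]\).
\end{enumerate}
By (L1), assume that all pairs of \(H\) are covered. Temporarily delete every edge that contains a pair \(S\) with \(\lambda(L_H(S))\le\eta\). The Lagrangian drops by at most \(\binom k2\eta\), so it remains above \(\lambda_{q-1}\). By (L1), the remainder has a set of at least \(q\) pairwise covered vertices that contains an edge. Choose \(K\) inside it; Lemma~\ref{lem:gadget} gives (a).

Each of the \(q!\) bijections, extended by \(*\), is illegal on \(H\). This is witnessed by one edge or by the edges supplying the image of a member of \(\W\). Let \(U\) consist of \(K\) and the vertices of all these witnesses. Form \(H^*\) from \(H[U]\) by adding the edges required for (a) and (b). This proves the claim.

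Let \((H_i,K_i,U_i)\), \(1\le i\le t\), list the finitely many resulting triples up to isomorphism, repeating one if necessary so that \(t\ge2\). Put \(F=H_1\times\cdots\times H_t\). Every \(k\)-graph of Lagrangian above \(\alpha\) receives a homomorphism from \(F\), so \(\pi(F)\le\alpha\) by (L3). By Lemma~\ref{lem:pattern}, it remains to rule out a homomorphism \(\phi:F\to G(X)\) with \(X\) admissible.

Give each vertex of \(F\) the colour of its image. If two vertices of \(\prod K_i\) differ in every coordinate, then \(\Gamma_2\) maps to their link by (a). Their images are therefore distinct and, by Lemma~\ref{lem:gadget}, not both in \(X\). So they have different colours. By Theorem~\ref{thm:GL}, after reordering the factors, the colouring of \(\prod K_i\) is given by a bijection \(\chi:K_1\to\Sigma\). Extend \(\chi\) by \(*\) to \(U_1\).

Let \(y\in U_1\setminus K_1\) and \(v\in K'=\prod_{i\ge2}K_i\). Choose \(v'\in K'\) differing from \(v\) in every coordinate. By (b), the vertex \((y,v)\) shares an edge with each \((y',v')\), \(y'\in K_1\). The images of the latter include all of \(Y\cup Z\), so \((y,v)\) has colour \(*\). Thus \((y,v)\) has colour \(\chi(y)\) throughout \(U_1\times K'\).

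By (a), the product \(H_2\times\cdots\times H_t\) has an edge \(\{v_1,\ldots,v_k\}\) inside \(K'\). For every edge \(e\) of \(H_1[U_1]\) and every bijection \(\sigma:e\to[k]\), the set
\begin{equation}\label{eq:lift}
 \{\phi(y,v_{\sigma(y)}):y\in e\}
\end{equation}
is an edge of \(G(X)\) with the same profile as \(e\). Hence every such profile is labelled or in \(\B\). By (c), some \(W\in\W\) has a homomorphism \(\psi\) to the labelled system of \(H_1[U_1]\).

Choose a colouring \(\kappa:W\to[r]\) showing that \(W\) is thin, and send \(w\in W\) to \(\phi(\psi(w),v_{\kappa(w)})\in X\). If \(A\subseteq W\) has label \(a\), then \(\psi(A)\) is the part of colour \(*\) of an edge \(e\) whose profile has label \(a\). Both \(\psi\) and \(\kappa\) are injective on \(A\), so we may choose \(\sigma\) in \eqref{eq:lift} with \(\sigma(\psi(w))=\kappa(w)\) on \(A\). The image of \(A\) thus has label \(a\) in \(X\). We have found a homomorphism from \(W\) to \(X\), contrary to admissibility.
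\end{proof}

\section{Higher minimum degrees}\label{sec:degrees}

Let \(\ell\ge2\), \(s=k-\ell\) and \(\alpha\in\N_c\cap[\delta,1-\delta]\). When \(s\) is large, we place the construction of Section~\ref{sec:ordinary} in the links of \(\ell\)-sets. When \(s\) is bounded, we control the product by a congruence condition. Attaching hypergraphs in links, expanding edges and relabelling extremal links at random are all used in~\cite[Section~5]{XY}.

\subsection{Links of large uniformity}

\begin{theorem}\label{thm:large-s}
There is \(s_0=s_0(c,\delta)\) such that \(\alpha\in\Pi^{\ell+s}_\ell\) for all \(s\ge s_0\) and \(\ell\ge2\).
\end{theorem}
\begin{proof}
Apply Section~\ref{sec:ordinary} in uniformity \(s\), obtaining an \(s\)-graph \(F_0\) with \(\pi(F_0)=\alpha\). Take \(q\ell\) disjoint \(k\)-edges, and put a new copy of \(F_0\) in the link of every \(\ell\)-subset of their union. Call the result \(F\). Greedy embedding gives \(\pi_\ell(F)\le\alpha\).

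For the lower bound, fix \(\varepsilon>0\). By Lemma~\ref{lem:pattern}, some \(F_0\)-hom-free \(G(X)\) has large blow-ups \(G\) of density at least \(\alpha-\varepsilon\), with colour proportions given by a fixed maximizer \(x\). Call the classes indexed by \(Y_0\) \emph{regular}. Every edge of \(G\) meets some regular class and has at most one vertex in each. Conversely, since \(\B\supseteq\B_0\), an \(s\)-set is an edge if it has at most one vertex in each regular class and at most one outside them.

Define a \(k\)-graph \(H\) on \(V(G)\) with two kinds of edges:
\begin{enumerate}
\item[(1)] the \(k\)-sets that meet some regular class and have fewer than \(\ell\) vertices in each;
\item[(2)] the disjoint unions of an edge of \(G\) and an \(\ell\)-subset of a regular class.
\end{enumerate}
Let \(S\) be an \(\ell\)-subset of a regular class. An edge through \(S\) is of kind (2), and since \(\ell\ge2\) the class in its definition is that of \(S\). The vertices of a class are interchangeable in \(G\), so \(L_H(S)=G-S\). Every edge of \(H\) meets a regular class, so any \(q\ell\) disjoint edges contain such a set \(S\) in their union. Hence \(H\) is \(F\)-free.

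An \(\ell\)-set inside a regular class, or outside all regular classes, is extended by every edge of \(G\) disjoint from it. Let \(S\) be any other \(\ell\)-set, and let \(T\) be a random \(s\)-set. Below we let the order of \(G\) tend to infinity first, and \(o(1)\) refers to \(s\to\infty\).

Suppose that \(\ell\ge3\). Then \(S\cup T\) is of kind (1) unless \(T\) has three vertices in one regular class, or meets a regular class containing at least \(\ell-2\) vertices of \(S\). There are at most three classes of the latter type. By Lemma~\ref{lem:weights}, the probability of failure is at most \(s^3\sum_vx_v^3+3s\max_vx_v=o(1)\).

Suppose that \(\ell=2\). With probability \(1-o(1)\), the set \(T\) lies in the regular classes disjoint from \(S\). By Lemma~\ref{lem:pattern}, with probability at least \(\alpha-o(1)\) it also repeats no class, and then \(S\cup T\) is of kind (1). If instead exactly one pair of \(T\) shares a class, then \(S\cup T\) is of kind (2). By Cauchy--Schwarz and \eqref{eq:q}, this has probability at least
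\[
 \binom s2\,\frac{1-o(1)}q\,(\alpha-o(1))\ge\delta\alpha-o(1).
\]
In both cases \(S\) has degree ratio above \(\alpha\) for large \(s\). Thus \(\pi_\ell(F)\ge\alpha-\varepsilon\) for every \(\varepsilon>0\).
\end{proof}

\subsection{Codegree and nearby degrees}

\begin{theorem}\label{thm:small-s}
For every \(s\ge1\) there is \(\ell_0=\ell_0(c,\delta,s)\) such that \(\alpha\in\Pi^{\ell+s}_\ell\) for all \(\ell\ge\ell_0\).
\end{theorem}

We choose new parameters. Fix an even \(q\ge(4s+4)/\delta\) and put \(\beta=\alpha(1-2/q)^{-s}\). Then \(\beta\in\N_c\cap[\delta,1-\delta/2]\). By Theorem~\ref{thm:ordinary} there is an \(h\)-graph \(F_0\) with \(\pi(F_0)=\beta\), where \(h>2s\) depends only on \(c,\delta,s\). Fix a prime \(p>\max(2^{q+1},q^{s+2})\), and let \(\ell\ge2(p+h+s)\). Let \(\widehat F\) be the \(k\)-graph with edges \(e\cup T_e\cup Z\) for \(e\in E(F_0)\), where \(Z\) and the \(T_e\) are disjoint new sets of sizes \(s\) and \(\ell-h\).

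Consider colourings by \([q]\). The \emph{sum} of a set is the sum modulo \(p\) of \(2^i\) over the colours \(i\) of its vertices. For \(i\ne j\), an \(\ell\)-set is \emph{critical of type \((i,j)\)} if it has \(h\) vertices of colour \(i\) and \(\ell-h\) of colour \(j\). Adding \(s\) vertices of colours other than \(i,j\) gives a \emph{special} \(k\)-set, which has only one critical subset. Special sets have at most \(q^{s+2}\) different sums. Fix a residue \(\tau\) that is not one of them. A colouring of a \(k\)-graph is now called \emph{legal} if it obeys three rules.
\begin{enumerate}
\item[(R1)] No edge is monochromatic or has sum \(\tau\).
\item[(R2)] Every edge containing a critical set is special.
\item[(R3)] No homomorphism from \(\widehat F\) sends \(V(F_0)\) into one colour class and all the \(T_e\) into another.
\end{enumerate}

\begin{lemma}\label{lem:class}
There are legally coloured \(n\)-vertex \(k\)-graphs with \(\delta_\ell\ge(\alpha-o(1))\binom ns\). For some \(\eta>0\) and all large \(n\), every legal colouring of an \(n\)-vertex \(k\)-graph with \(\delta_\ell\ge(\alpha-\eta)\binom ns\) uses all \(q\) colours.
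\end{lemma}
\begin{proof}
Take balanced classes \(V_1,\ldots,V_q\). For each \(i\ne j\) and each \(s\)-set \(Z\) outside \(V_i\cup V_j\), independently choose a random relabelling \(G_{i,j,Z}\) of an \(F_0\)-hom-free \(h\)-graph on \(V_i\) of density \(\beta-o(1)\). For \(S\) critical of type \((i,j)\), include \(S\cup Z\) when \(S\cap V_i\) is an edge of \(G_{i,j,Z}\). Also include every \(k\)-set that satisfies (R1) and contains no critical set. This colouring is legal. By Chernoff's bound we may assume that every critical set has degree ratio \(\beta(1-2/q)^s+o(1)=\alpha+o(1)\).

Let \(S\) be a noncritical \(\ell\)-set. A random extension \(S\cup Z\) violates (R1) with probability at most \(2/q+o(1)\). Suppose it contains a critical set of type \((i,j)\). Then \(S\) has at least \(\ell-h-s\) vertices of colour \(j\), between \(h-s\) and \(h+s\) of colour \(i\), and at most \(s\) of other colours. So \(S\) determines \((i,j)\). Moreover \(Z\) meets \(V_i\cup V_j\), which has probability at most \(2s/q+o(1)\). The degree ratio of \(S\) is therefore at least \(1-\delta/2-o(1)>\alpha\).

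Now suppose that a legal colouring uses at most \(q-1\) colours and that \(\delta_\ell\ge\frac\alpha2\binom ns\). The largest class \(V_j\) spans no edge, so the second largest class \(V_i\) has \(\Omega(n)\) vertices. Fix an \((\ell-h)\)-set \(T\subseteq V_j\), and average the degree of \(e\cup T\) over the \(h\)-sets \(e\subseteq V_i\). By (R2) all extensions avoid \(V_i\cup V_j\). By (R3) each such \(s\)-set extends a proportion at most \(\beta+o(1)\) of the sets \(e\cup T\). Hence the minimum degree ratio is at most \(\beta(1-2/(q-1))^s+o(1)\), which is bounded away from \(\alpha\).
\end{proof}

\begin{lemma}[Bounded witnesses]\label{lem:witness}
There is \(m_1\) such that, for every \(\varepsilon>0\) and all large \(n\), each \(n\)-vertex \(k\)-graph \(H\) with \(\delta_\ell(H)\ge(\alpha+\varepsilon)\binom ns\) has a subgraph of order at most \(m_1\) with no legal colouring.
\end{lemma}
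\begin{proof}
Fix a large \(m\), independent of \(\varepsilon\). An \emph{anchor} is an ordered \(m\)-set that induces minimum \(\ell\)-degree at least \((\alpha-\eta)\binom ms\). By concentration, at least half of all ordered \(m\)-sets are anchors. For large \(n\) we can thus find as many disjoint anchors as we wish. By Lemma~\ref{lem:class}, a legal colouring of an anchor is a surjection \(\chi:[m]\to[q]\).

Put \(L=q|V(\widehat F)|\). We say that \(L\) disjoint anchors \emph{refute} a surjection \(\chi\) if, after adding at most \(L\) vertices, they induce a \(k\)-graph with no legal colouring that equals \(\chi\) on each of them. We claim that any \(N\) disjoint anchors include \(L\) that refute \(\chi\), provided \(N=N(\varepsilon)\) and then \(n\) are large.

Colour all \(N\) anchors by \(\chi\). For \(a\in[q/2]\), choose a set \(A_a\) of \(N\) vertices of colour \(2a-1\) and a set \(T_a\) of \(\ell-h\) vertices of colour \(2a\). Let \(U_a\) consist of the vertices outside the anchors that lie in an edge through \(e\cup T_a\) for some \(h\)-set \(e\subseteq A_a\). By (R2), a vertex of \(U_a\) cannot have colour \(2a-1\) or \(2a\). If some vertex lies in every \(U_a\), then \(q/2\) edges leave it no colour.

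Otherwise \(|U_a|\le(1-2/q)n\) for some \(a\). Each \(e\cup T_a\) has at least \((\alpha+\varepsilon-o(1))\binom ns\) extensions inside \(U_a\). Some \(s\)-set therefore extends \(e\cup T_a\) for at least \((\beta+\varepsilon/2)\binom Nh\) sets \(e\). These sets contain a copy of \(F_0\), which violates (R3). In both cases at most \(L\) vertices are involved, proving the claim.

Now apply Ramsey's theorem to the \(L\)-sets of anchors, once for each \(\chi\). By the claim we obtain \(Lq^m\) disjoint anchors, any \(L\) of which refute every \(\chi\). Take their union together with the added vertices of all these refutations. Its order is bounded independently of \(\varepsilon\). In a legal colouring some \(L\) of the anchors would be coloured alike, which is impossible.
\end{proof}

The next proof compares product edges with the same projections. A \(3\times3\) instance of this idea appears in~\cite{LiLiuSingle}.

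\begin{proof}[Proof of Theorem~\ref{thm:small-s}]
Let \(H\) be as in Lemma~\ref{lem:witness}. Since \(h+s\le\ell\), we can embed \(\widehat F\) greedily in \(H\). Deleting boundedly many vertices preserves the degree condition with a smaller \(\varepsilon\). We can therefore find \(2p\) disjoint \emph{pieces} of bounded order, each containing \(\widehat F\) and having no legal colouring. Let \(U\) be their union, and add an edge through every \(\ell\)-subset of \(U\). Let \((H_i,U_i)\), with their pieces, list the finitely many \(k\)-graphs that arise, and put \(F=\prod H_i\). By \eqref{eq:product}, \(\pi_\ell(F)\le\alpha\).

By Lemma~\ref{lem:class}, it suffices to show that \(F\) has no legal colouring. Suppose that \(\chi\) is one. A \emph{swap} replaces two vertices \(x,y\in\prod U_i\), differing in every coordinate, by the vertices \(x',y'\) obtained by exchanging some of their coordinates. It is \emph{bad} if the multisets \(\{\chi(x),\chi(y)\}\) and \(\{\chi(x'),\chi(y')\}\) differ. Since \(p>2^{q+1}\), a bad swap changes the sum.

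Suppose there are \(p-1\) bad swaps that are disjoint in every coordinate. Their \(2(p-1)\le\ell\) vertices lie in an edge of \(F\), and performing any subset of the swaps gives another edge. By the Cauchy--Davenport theorem, the subset sums of \(p-1\) nonzero residues cover all residues modulo \(p\). One of these edges has sum \(\tau\), contrary to (R1). A maximal family of bad swaps disjoint in every coordinate thus uses fewer than \(2p\) vertices of each factor. It misses a piece \(W_i\) of each \(H_i\), and \(\prod W_i\) contains no bad swap.

We show that \(\chi\) depends on at most one coordinate on \(\prod W_i\). Let \(\mathbf e(x)\in\mathbb R^q\) be the indicator vector of \(\chi(x)\). Suppose that \(\chi\) depends on the first coordinate, and write the vertices as \((a,v)\) with \(a\in W_1\). If \(v,v'\) differ in all the other coordinates, then
\[
 \mathbf e(a,v)-\mathbf e(b,v)=\mathbf e(a,v')-\mathbf e(b,v').
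\]
As \(|W_i|\ge3\), any two values of \(v\) differ everywhere from a common third value. So this difference does not depend on \(v\). It is nonzero for some \(a,b\), and then it determines \(\mathbf e(a,v)\). Hence \(\mathbf e(a,v)\), and with it every \(\mathbf e(a',v)\), is independent of \(v\).

We may therefore assume that \(\chi(a,v)=\chi_1(a)\) on \(\prod W_i\). The colouring \(\chi_1\) of the piece \(W_1\) is illegal. A violation is a homomorphism \(\psi_1\) into this piece, from a single edge or from \(\widehat F\), with forbidden colours. The same \(k\)-graph has a homomorphism \(\psi_i\) into every other piece \(W_i\). The product of the \(\psi_i\) gives the same violation in \(F\), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Theorem~\ref{thm:ordinary} covers \(\ell=1\), and Theorem~\ref{thm:large-s} covers \(\ell\ge2\) with \(k-\ell\ge s_0\). For large \(k\), Theorem~\ref{thm:small-s} covers the finitely many remaining values of \(k-\ell\).

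For the last assertion, assume \(\delta\le1/3\). By~\cite[Theorem~1.1]{ADLY}, the set \(\Pi^k\) is closed under \(f(x)=((k-1)/(k-x))^{k-1}\), and \(\Pi^k_\ell\) is closed under \(f(x)=1/(2-x)\) when \(\ell\ge k/2\). Both maps are increasing and continuous, fix \(1\), and satisfy \(x<f(x)\le1/(2-x)\) on \([0,1)\). In particular \(f(1/3)<2/3\). Every \(\alpha\in\N_c\cap(2/3,1)\) thus has an iterated preimage in \([1/3,2/3]\). By Lemma~\ref{lem:closure} this preimage lies in \(\N_c\), and hence in \(\Pi^k_\ell\). So does \(\alpha\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (i) implies (ii), and Lemma~\ref{lem:necessary} shows that (ii) implies (iii). Zero is the density of a single edge. Every other \(\alpha\) in (iii) lies in some \(\N_c\cap[\delta,1-\delta]\), so Theorem~\ref{thm:ordinary} gives (i).
\end{proof}

\end{document}
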